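\documentclass{llncs}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb}
\usepackage{enumerate}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\renewcommand{\phi}{\varphi}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle{#1},{#2}\rangle}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\dz}[1]{\lVert #1\rVert_{\Z}}

\title{Simple Games that Are Almost Weighted:\\ Optimal Bounds on Margins, Weights and Banzhaf Values}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}

\begin{document}
\maketitle

\begin{abstract}
\noindent
A simple game with $n$ players is a weighted voting game precisely when its critical threshold value $\alpha$ is below~$1$, but the margin $1-\alpha$ can be as small as $n^{-\Theta(n)}$. We determine how much of this fragility remains when an $\eps$-fraction of the coalitions may be disregarded. Let $K=(1/\eps)^{O(\log\log(1/\eps))}$. We prove that every weighted voting game then has margin at least $1/(K\sqrt n)$, and that it is $\eps$-close to a game with integer weights at most $K\sqrt n$. It is also $\eps$-close to every simple game whose Banzhaf values and fraction of winning coalitions are within Euclidean distance $1/K$ of its own. All three bounds are optimal up to the constant in the exponent. For the last two, this closes the gap left by De, Diakonikolas, Feldman and Servedio (JACM, 2014), whose bound was $(1/\eps)^{O(\log^2(1/\eps))}$. We deduce a version of the Taylor--Zwicker theorem that does not depend on~$n$: every simple game that is $\eps$-far from being weighted has a trade on at most $K$ distinct coalitions. Such a trade can be found by evaluating $K$ coalitions.
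\end{abstract}

\section{Introduction}\label{sec_intro}

A committee that decides by yes/no votes is described by the groups of members that can pass a proposal. The most convenient description gives each member a number of votes and fixes a quota. Not every rule has this form. A central theme in the theory of simple games~\cite{TZ99} is to tell the rules that do from those that do not, and to measure how far apart they are.

Formally, a \emph{simple game} $(N,v)$ has a set $N$ of $n$ \emph{players} and a monotone function $v\colon 2^N\to\{0,1\}$ with $v(\varnothing)=0$ and $v(N)=1$. A \emph{coalition} $S\subseteq N$ is \emph{winning} if $v(S)=1$ and \emph{losing} otherwise. The game is a \emph{weighted voting game}, or just \emph{weighted}, if there are weights $w_i\ge 0$ and a quota $q$ such that $S$ wins if and only if $w(S)=\sum_{i\in S}w_i\ge q$.

There are three standard ways to single out the weighted games. The first uses payoffs. The \emph{critical threshold value}~\cite{GHS13} is
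\[
\alpha=\min_{p\ge 0}\ \max_{W\text{ winning},\ L\text{ losing}}\ \frac{p(L)}{p(W)}\,,
\]
and the game is weighted if and only if $\alpha<1$. Hof, Kern, Kurz, Pashkovich and Paulusma~\cite{HKKPP18} proved that $\alpha\le n/4$ for all simple games, as conjectured in~\cite{FK14}.

The second uses voting power. We identify a coalition $S$ with the vector $x\in\{-1,1\}^N$ that has $x_i=1$ exactly for $i\in S$, and we write $f=2v-1$. Expectations are taken over a uniformly random~$x$. The \emph{Chow vector} of the game is
\[
\chi(v)=\E\,[f(x)\,(1,x)]\in\R^{n+1}\,.
\]
Its first entry records the fraction of winning coalitions. The others are the \emph{Banzhaf values}, that is, the probabilities that the individual players are decisive. Chow~\cite{Ch61} proved that a weighted game shares its Chow vector with no other game; see also~\cite{DS79}.

The third uses exchanges of players. A \emph{trade} of length $k$ consists of $k$ winning and $k$ losing coalitions, repetitions allowed, such that each player lies in equally many of both kinds. A game is weighted if and only if it has no trade~\cite{El61,TZ92}.

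These are exact statements, and a single coalition can upset each of them. We study what they say about games that agree on most coalitions. For simple games $u$ and $v$ on~$N$, let $d(u,v)$ be the fraction of coalitions on which they differ. Let $d(v)$ be the minimum of $d(u,v)$ over all weighted games~$u$. Logarithms are binary. The following known example limits what can be expected.

\begin{example}\label{ex}
H{\aa}stad~\cite{Ha94} and Alon and Vu~\cite{AV97} constructed weighted games with $m$ players in which every representation by integers has a weight of at least $m^{(1/2-o(1))m}$. For $\eps=2^{-m-2}$, no other game is within distance $\eps$ of such a game. Hence weights of size $(1/\eps)^{(1/2-o(1))\log\log(1/\eps)}$ may be needed even if an error of $\eps$ is allowed.
\end{example}

Is this as bad as it gets, or can a game with many more than $\log(1/\eps)$ players be much worse? The best upper bound that we know of is due to De, Diakonikolas, Feldman and Servedio~\cite{DDFS14} and has $\log^2(1/\eps)$ in the exponent. We show that the example is the worst case, up to the constant in the exponent. Throughout, $0<\eps\le\frac14$ and
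\[
K(\eps)=(1/\eps)^{C\log\log(1/\eps)}\,,
\]
where $C$ is an absolute constant that may change from one statement to the next. Dividing $\eps$ by a constant, or replacing $K(\eps)$ by a fixed power of $K(\eps)/\eps$, only changes~$C$.

\subsubsection*{Our Results.}
Section~\ref{sec_proof} proves the main theorem. For every weighted game there is an affine function, with coefficient vector of length at most $K(\eps)$, that is at least $1$ on winning coalitions and at most $-1$ on losing coalitions, up to an average shortfall of~$\eps$. The number of players does not enter.

In Section~\ref{sec_cons} we derive three consequences for a weighted game~$v$. After discarding an $\eps$-fraction of the coalitions, its critical threshold value is at most $1-1/(K(\eps)\sqrt n)$. It is within distance $\eps$ of a game with integer weights at most $K(\eps)\sqrt n$. Finally, every simple game $u$ satisfies
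\[
d(u,v)\le\eps+K(\eps)\,\norm{\chi(u)-\chi(v)}\,,
\]
where $\norm{\cdot}$ is the Euclidean norm. Each of these statements is false for $C<\frac12$.

In Section~\ref{sec_trades} we turn to arbitrary simple games. If $d(v)>\eps$, then $v$ has a trade on at most $K(\eps)$ distinct coalitions, of length at most $2^{K(\eps)}$. So a game without short trades is almost weighted, however many players it has. We do not claim that these two bounds are optimal.

Section~\ref{sec_algo} gives two randomized algorithms. One recovers a weighted game up to distance $\eps$ from its Chow vector with $n^2K(\eps)$ operations. The other finds a trade in a game with $d(v)>\eps$ by evaluating $K(\eps)$ coalitions.

\medskip
\noindent
{\bf Related Work.}
Quantitative forms of Chow's theorem were proved by Goldberg~\cite{Go06}, with a dependence on~$n$, and by O'Donnell and Servedio~\cite{OS11}, without one. Write $\Delta=\norm{\chi(u)-\chi(v)}$. The bound of~\cite{DDFS14} is $d(u,v)\le 2^{-\Omega(\log^{1/3}(1/\Delta))}$, and ours is $d(u,v)\le\Delta^{\Omega(1/\log\log(1/\Delta))}$. Diakonikolas and Kane~\cite{DK19} obtained bounds independent of $n$ for polynomial threshold functions.

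Servedio~\cite{Se07} showed that integer weights of size $\sqrt n\,2^{\tilde O(1/\eps^2)}$ suffice to approximate a weighted game. He also observed that the factor $\sqrt n$ is needed and that Example~\ref{ex} gives a lower bound. The dependence on $\eps$ was improved in~\cite{DS13}, and then to $(1/\eps)^{O(\log^2(1/\eps))}$ in~\cite{DDFS14}. The same factor appears in the running time of the reconstruction algorithm of~\cite{DDFS14}. The exact inverse Banzhaf problem is {\sf NP}-hard~\cite{DP19}.

The known upper bounds on the length of a shortest trade are of the form $n^{O(n)}$~\cite{GS11,KM21}, and no fixed length suffices to characterize weighted games~\cite{TZ99}. Weightedness can be tested with $\mathrm{poly}(1/\eps)$ evaluations~\cite{MORS10}, but that test may err in both directions and does not produce a trade. Einy and Haimanko~\cite{EH26} study approximate weightedness and the critical threshold value for games with large classes of players.

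Our main tool is an inverse theorem of Littlewood--Offord type. Its proof uses Fourier level sets as in Hal\'asz~\cite{Hal77}, dissociated sets as in Arak~\cite{Ar81} and Tao and Vu~\cite{TV09}, and integer points near a line as in Rudelson and Vershynin~\cite{RV08}. For concentration probability~$\rho$, Arak already obtained a structure of rank $O(\log(1/\rho))$, while the sharp size bounds of Nguyen and Vu~\cite{NV11} concern bounded rank. What we need is a bound on a determinant at logarithmic rank, with no exceptional coordinates. Bounding weights at a vertex of a polyhedron goes back to~\cite{MTT61} and was used for approximation in~\cite{DS13}.

\section{The Proof of the Main Theorem}\label{sec_proof}

For an affine function $h(x)=\theta+\ip{w}{x}$ we write $\norm{h}=\norm{(\theta,w)}=(\E h^2)^{1/2}$. A function $f\colon\{-1,1\}^N\to\{-1,1\}$ is a \emph{threshold function} if $fh>0$ everywhere for some affine~$h$. Weighted games give threshold functions. For any $f$, the \emph{shortfall} of $h$ is
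\[
\sigma(f,h)=\E\,(1-f(x)h(x))_+\,,\qquad\text{where } t_+=\max\{t,0\}\,.
\]
If $w\ge0$, let $u_h$ be the game in which a coalition wins if and only if $h(x)>0$, except that $\varnothing$ always loses and $N$ always wins. This game has weights~$w$, unless the exception takes effect, in which case it has all weights equal to~$1$.

\begin{remark}\label{rem}
Let $v$ be a simple game and $f=2v-1$. Replacing each $w_i$ by $|w_i|$ does not increase $\sigma(f,h)$. Indeed, suppose that $w_i<0$ and consider two points that differ only in coordinate~$i$. Changing the sign of $w_i$ swaps the two values $a<b$ of $h$ on them. If $f$ is constant on the pair, then its contribution is unchanged. Otherwise, by monotonicity, it changes from $(1+b)_++(1-a)_+$ to $(1+a)_++(1-b)_+$, which is no larger.

Moreover, if $w\ge 0$, then $u_h$ differs from $v$ only where $fh\le0$. Hence $d(u_h,v)\le\sigma(f,h)$. It follows that $d(v)\le\sigma(f,h)$ for every affine~$h$.
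\end{remark}

We first show that if many coalitions lie near a hyperplane, then its normal vector is close to a subspace spanned by an integer matrix of small rank and small determinant. We then shrink the component in this subspace by linear programming. For $I\subseteq N$, let $w_I$ be the restriction of $w$ to~$I$. In the next two statements we assume that $\ell\ge2$ and
\begin{equation}\label{eq_conc}
\Pr\big[\,|\theta+\ip{w}{x}|\le1\,\big]\ge\rho=2^{-\ell}\,.
\end{equation}

\begin{lemma}\label{lem_free}
Assume~\eqref{eq_conc}. For every $I\subseteq N$ there are a set $J\subseteq I$ with $|J|\le\ell$ and a matrix $B\in\{-1,0,1\}^{I\times J}$ with linearly independent columns such that $|w_i-(Bw_J)_i|\le1$ for all $i\in I$.
\end{lemma}

\begin{proof}
Call $J$ \emph{free} if $|\ip{\tau}{w_J}|>1$ for all nonzero $\tau\in\{-1,0,1\}^J$. Let $J$ be a maximal free subset of~$I$. The $2^{|J|}$ values of $\ip{w_J}{x_J}$ differ pairwise by more than~$2$. So once $x$ is fixed outside~$J$, at most one choice of $x_J$ satisfies the event in~\eqref{eq_conc}. Hence $|J|\le\ell$.

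Let the rows of $B$ indexed by $J$ form the identity matrix. For $i\in I\setminus J$, the set $J\cup\{i\}$ is not free, and a vector $\tau$ witnessing this has $\tau_i\ne0$. Take $-\tau_i\tau_J$ as row~$i$. \qed
\end{proof}

\begin{theorem}\label{thm_inv}
Assume~\eqref{eq_conc}. Then $w=Ag+e$, where $A$ is an integer matrix with $r\le2\ell$ linearly independent columns, $g\in\R^r$, and
\[
\sqrt{\det(A^{\top}A)}\le 2^{O(\ell)}\ell^{3\ell}\,,\qquad \norm{e}\le 2^{O(\ell)}\,.
\]
\textup(We allow $r=0$, with determinant~$1$.\textup)
\end{theorem}

\begin{proof}
Let $\dz{t}$ be the distance from $t$ to the nearest integer, and let $|\cdot|$ denote Lebesgue measure for subsets of~$\R$.

\smallskip\noindent
\emph{Step 1: many multiples of $w$ are almost integral.}
The function
\[
F(t)=\int_{-1/4}^{1/4}(1-4|\xi|)\,\mathrm{e}^{\mathrm{i}\pi\xi t}\,d\xi=\frac14\left(\frac{\sin(\pi t/8)}{\pi t/8}\right)^2
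\]
is nonnegative, and it is at least $\frac18$ on $[-1,1]$. Using $|\cos\pi t|\le\exp(-2\dz{t}^2)$, we obtain
\[
\frac\rho8\le\E\,F(\theta+\ip{w}{x})\le\int_{-1/4}^{1/4}\prod_{i\in N}|\cos\pi\xi w_i|\,d\xi\le\int_{-1/4}^{1/4}\exp\Big(-2\sum_{i\in N}\dz{\xi w_i}^2\Big)\,d\xi\,.
\]
Let $\Xi$ be the set of $\xi\in[-\frac14,\frac14]$ with $\sum_i\dz{\xi w_i}^2\le\ell$. The last integral is at most $|\Xi|+\frac12\mathrm{e}^{-2\ell}\le|\Xi|+\rho/16$. Thus $|\Xi|\ge\rho/16$.

Let $X$ be the set of players $i$ for which the average of $\dz{\xi w_i}^2$ over $\xi\in\Xi$ exceeds $(16\ell)^{-2}$. These averages sum to at most~$\ell$, so $|X|\le256\ell^3$. We put $I=N\setminus X$ and treat $I$ and $X$ separately.

\smallskip\noindent
\emph{Step 2: the nearest integer vectors span a small subspace.}
Apply Lemma~\ref{lem_free} to~$I$, obtaining $J$ and~$B$. By the Cauchy--Schwarz inequality, the average of $\sum_{j\in J}\dz{\xi w_j}$ over $\Xi$ is at most $|J|/(16\ell)\le\frac1{16}$. Hence the set $\Xi'$ of all $\xi\in\Xi$ for which this sum is at most $\frac18$ has $|\Xi'|\ge\rho/32$.

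For $\xi\in\Xi'$, let $z=z(\xi)\in\Z^I$ be an integer vector nearest to $\xi w_I$. As $\xi\in\Xi$, we have
\begin{equation}\label{eq_near}
\norm{z(\xi)-\xi w_I}\le\sqrt\ell\,.
\end{equation}
For each $i\in I$,
\[
|\xi w_i-(Bz_J)_i|\le|\xi|\,|w_i-(Bw_J)_i|+\sum_{j\in J}|\xi w_j-z_j|\le\frac14+\frac18<\frac12\,.
\]
Since $(Bz_J)_i$ is an integer, it equals $z_i$. So $z=Bz_J$. Therefore the finite set $Z=\{z(\xi)\mid\xi\in\Xi'\}$ spans a subspace $V\subseteq\R^I$ of dimension $s\le\ell$. Note that $0=z(0)\in Z$.

\smallskip\noindent
\emph{Step 3: the integer points of $V$ are dense.}
If $w_I\neq0$, then by~\eqref{eq_near} the values of $\xi$ that give the same $z$ lie in an interval of length $2\sqrt\ell/\norm{w_I}$. Comparing with $|\Xi'|\ge\rho/32$ gives
\begin{equation}\label{eq_count}
\norm{w_I}\le64\sqrt\ell\,|Z|/\rho\,,
\end{equation}
which also holds for $w_I=0$. If $|Z|\le2\ell$, then $\norm{w_I}\le2^{O(\ell)}$. In this case let $A_I$ have no columns and put $e_I=w_I$.

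Now suppose that $|Z|>2\ell$, so $s\ge1$. Let the columns of $A_I$ be a basis of the lattice $V\cap\Z^I$, and let $D_I=\sqrt{\det(A_I^\top A_I)}$. Write $w_I=w'+e_I$, where $w'$ is the orthogonal projection of $w_I$ onto~$V$. Some $\xi\in\Xi'$ has $|\xi|\ge\rho/128$, so~\eqref{eq_near} gives $\norm{e_I}\le128\sqrt\ell/\rho\le2^{O(\ell)}$.

Projecting~\eqref{eq_near} onto $V$ shows that $Z$ lies within distance $\sqrt\ell$ of the segment $\{\xi w'\mid |\xi|\le\frac14\}$. So $Z$ lies in a box in $V$ with one side of length $\frac12\norm{w_I}+2\sqrt\ell$ and $s-1$ sides of length $2\sqrt\ell$. By~\eqref{eq_count}, the first side is at most $34\sqrt\ell\,|Z|/\rho$.

For a lower bound on the volume we use an argument of Blichfeldt~\cite{Bl21}. The convex hull of $Z$ has dimension~$s$. Inserting the points one at a time gives a triangulation into at least $|Z|-s\ge|Z|/2$ simplices with vertices in~$Z$. Each simplex has volume at least $D_I/s!$. Therefore
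\[
\frac{|Z|}{2}\cdot\frac{D_I}{s!}\le\frac{34\sqrt\ell\,|Z|}{\rho}\,(2\sqrt\ell)^{s-1}\,,
\qquad\text{and so}\qquad D_I\le34\cdot4^\ell\,\ell^{3\ell/2}\,.
\]

\noindent
\emph{Step 4: the remaining players.}
Apply Lemma~\ref{lem_free} to $X$ and call the resulting matrix~$A_X$. It has at most $\ell$ columns, each of norm at most $\sqrt{|X|}\le16\ell^{3/2}$. By Hadamard's inequality, $\sqrt{\det(A_X^\top A_X)}\le16^\ell\ell^{3\ell/2}$. The distance from $w_X$ to the column space of $A_X$ is at most $\sqrt{|X|}$. The block diagonal matrix $A$ with blocks $A_I$ and $A_X$ has all the required properties. \qed
\end{proof}

\begin{theorem}[Main Theorem]\label{thm_main}
For every threshold function $f$, in any number of variables, there is an affine function $h$ with
\[
\norm{h}\le K(\eps)\qquad\text{and}\qquad\sigma(f,h)\le\eps\,.
\]
If $f$ comes from a weighted voting game, then $h$ can be chosen with $w\ge0$.
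\end{theorem}

\begin{proof}
The last sentence follows from Remark~\ref{rem}. For the rest we may assume that $\eps$ is smaller than a suitable absolute constant. Put $\rho=\eps/2=2^{-\ell}$. We have to achieve $\norm{h}\le\ell^{O(\ell)}$.

Choose $h_0(x)=\theta+\ip{w}{x}$ with $fh_0>0$ everywhere. Scale $h_0$ so that the least $t$ with $\Pr[|h_0|\le t]\ge\rho$ is $t=1$. Then~\eqref{eq_conc} holds, and $\Pr[|h_0|<1]<\rho$. Write $w=Ag+e$ as in Theorem~\ref{thm_inv}, and put
\[
\Sigma=A^\top A\,,\qquad D=\sqrt{\det\Sigma}\,,\qquad M=1+\ell\norm{e}\,.
\]
Let $Y$ be the finite set of all $y\in\Z^r$ with $y^\top\Sigma^{-1}y\le2\ell^3$. For $y\in Y$ let $b(y)=\theta+\ip{g}{y}$. Consider the following system in the unknowns $(\theta',g')\in\R^{r+1}$, with one constraint for each $y\in Y$:
\begin{equation}\label{eq_lp}
\theta'+\ip{g'}{y}\ \begin{cases}\ \ge M&\text{if } b(y)>M,\\ \ =b(y)&\text{if } |b(y)|\le M,\\ \ \le-M&\text{if } b(y)<-M.\end{cases}
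\end{equation}
It has the solution $(\theta,g)$. The matrix $A\Sigma^{-1}A^\top$ is the orthogonal projection onto the column space of~$A$, so its diagonal entries are at most~$1$. Hence $Y$ contains the rows of~$A$, as well as~$0$. So the vectors $(1,y)$ with $y\in Y$ span $\R^{r+1}$, and the polyhedron~\eqref{eq_lp} has a vertex $(\theta',g')$. We define
\[
h(x)=\theta'+\ip{Ag'+e}{x}\,.
\]

We first bound $\norm h$. At the vertex, $r+1$ linearly independent constraints are tight, say those of $y_0,\dots,y_r$. Let $G$ be the square matrix with rows $(1,\Sigma^{-1/2}y_k)$. It maps $(\theta',\Sigma^{1/2}g')$ to a vector with entries in $[-M,M]$. The matrix with rows $(1,y_k)$ is integral and nonsingular, so $|\det G|\ge1/D$. Every singular value of $G$ is at most $R=\sqrt{(r+1)(1+2\ell^3)}$. Hence the least one is at least $1/(DR^r)$. Since $\norm{\Sigma^{1/2}g'}=\norm{Ag'}$ and $r\le2\ell$, we obtain
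\[
\norm{h}\le DR^rM\sqrt{r+1}+\norm{e}\le\ell^{O(\ell)}\,.
\]

We now bound the shortfall. Fix an orthonormal basis $a_1,\dots,a_r$ of the column space of~$A$. Call $x$ \emph{typical} if $|\ip{e}{x}|\le\ell\norm{e}$ and $|\ip{a_k}{x}|\le\ell$ for all~$k$. Let $x$ be typical and put $y=A^\top x$. Then $y^\top\Sigma^{-1}y=\sum_k\ip{a_k}{x}^2\le2\ell^3$, so $y\in Y$. Moreover,
\[
h_0(x)=b(y)+\ip{e}{x}\,,\qquad h(x)=\theta'+\ip{g'}{y}+\ip{e}{x}\,,\qquad|\ip{e}{x}|\le M-1\,.
\]
If $|b(y)|\le M$, then $h(x)=h_0(x)$. Otherwise $h(x)$ and $h_0(x)$ both have the sign of $b(y)$, and $|h(x)|\ge1$. In both cases $(1-f(x)h(x))_+$ is at most~$1$, and it is $0$ unless $|h_0(x)|<1$. So the typical points contribute at most $\rho$ to $\sigma(f,h)$.

By Hoeffding's inequality, $x$ is atypical with probability at most $2(r+1)\mathrm{e}^{-\ell^2/2}$. By the Cauchy--Schwarz inequality, these points contribute at most
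\[
(1+\norm{h})\sqrt{2(r+1)}\;\mathrm{e}^{-\ell^2/4}\le\ell^{O(\ell)}\mathrm{e}^{-\ell^2/4}\le\rho\,,
\]
as $\ell$ is large. Hence $\sigma(f,h)\le2\rho=\eps$. \qed
\end{proof}

\section{Margins, Weights and Banzhaf Values}\label{sec_cons}

We now translate Theorem~\ref{thm_main} into statements about games.

\begin{theorem}\label{thm_cons}
Let $(N,v)$ be a weighted voting game with $n$ players, and let $K=K(\eps)$.
\begin{enumerate}[\rm(a)]
\item There is a payoff vector $p\ge0$ such that, with at most $\eps2^n$ exceptions, winning coalitions have $p(W)\ge1$ and losing coalitions have $p(L)\le1-1/(K\sqrt n)$.
\item There is a weighted voting game $u$ with $d(u,v)\le\eps$ whose weights form a nonnegative integer vector $z$ with $\norm{z}\le K\sqrt n$.
\item Every simple game $u$ on $N$ satisfies $d(u,v)\le\eps+K\norm{\chi(u)-\chi(v)}$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $f=2v-1$. By Theorem~\ref{thm_main}, there is a function $h(x)=\theta+\ip{w}{x}$ with $w\ge0$, $\sigma(f,h)\le\eps/4$ and $\norm{h}\le(1/\eps)^{O(\log\log(1/\eps))}$. Call a coalition \emph{exceptional} if $f(x)h(x)<\frac12$. By Markov's inequality, at most an $(\eps/2)$-fraction of the coalitions is exceptional.

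(a) We have $h(x)=2w(S)-c$, where $c=w(N)-\theta\le\sqrt{n+1}\,\norm{h}$. Apart from the exceptions, $2w(W)\ge c+\frac12$ and $2w(L)\le c-\frac12$. If $c<\frac12$, then all losing coalitions are exceptional and $p\equiv1$ works. Otherwise $p=2w/(c+\frac12)$ gives $p(W)\ge1$ and $p(L)\le1-1/(c+\frac12)$.

(b) Let $T=\sqrt{2n/\eps}$, and round each $Tw_i$ to a nearest integer~$z_i$. Then $\norm{z-Tw}^2\le n/4$. By Chebyshev's inequality, $|\ip{z-Tw}{x}|\ge T/2$ has probability at most $n/T^2=\eps/2$. So $h'(x)=T\theta+\ip{z}{x}$ satisfies $fh'>0$ with probability at least $1-\eps$. As $\norm{z}\le T\norm{h}+\sqrt n$, the game $u_{h'}$ is as required.

(c) Let $f'=2u-1$. Since $|f-f'|=f\cdot(f-f')\le2$, we have at every point
\[
|f-f'|=(f-f')h+|f-f'|\,(1-fh)\le(f-f')h+2(1-fh)_+\,.
\]
Taking expectations gives $2d(u,v)\le\norm{h}\,\norm{\chi(v)-\chi(u)}+2\sigma(f,h)$. \qed
\end{proof}

The proof of (c) works for every function $f'$ with values in $[-1,1]$, if $2d(u,v)$ is read as $\E|f-f'|$. A lower bound in that setting appears in~\cite{DDFS14}. We show next that the bounds cannot be improved even for simple games. As in~\cite{HKKPP18}, we use a feasible point of minimum norm.

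\begin{proposition}\label{prop_tight}
Let $c<\frac12$. Each part of Theorem~\ref{thm_cons} fails for arbitrarily small $\eps$ if $K=(1/\eps)^{c\log\log(1/\eps)}$.
\end{proposition}

\begin{proof}
Let $v$ be a game from Example~\ref{ex}, with $m$ players. Let $H\ge m^{(1/2-o(1))m}$ be the least possible maximum weight in an integer representation. We may delete all players who are never decisive, as this keeps $H$ and does not increase~$m$. Put $\eps=2^{-m-2}$. It suffices to show that each part forces $K\ge H/m^{O(1)}$.

For (b) this is immediate, since $u=v$. In (a) there are no exceptions, and we may assume that $p_i\le1$ for all~$i$. For $Q=2m^{3/2}K$, the weights $\lceil Qp_i\rceil$ and the quota $Q$ represent~$v$. So $H\le Q+1$.

For (c), let $h(x)=\theta+\ip{w}{x}$ have minimum norm subject to $fh\ge1$ everywhere. Every player is decisive somewhere, so $w_i\ge1$ for all~$i$. Rounding the coefficients of $(m+1)h$ gives an integer representation, so $H\le(m+1)\norm{h}+1$. By optimality, $(\theta,w)=\sum_x\lambda_xf(x)(1,x)$ for multipliers $\lambda_x\ge0$ that vanish unless $f(x)h(x)=1$. Taking the scalar product with $(\theta,w)$ gives $\sum_x\lambda_x=\norm{h}^2$. Thus $\mu=\lambda/\norm{h}^2$ is a probability distribution with
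\[
\Big\lVert\sum_x\mu_xf(x)(1,x)\Big\rVert=1/\norm{h}\,.
\]
As $w>0$, it is supported on minimal winning and maximal losing coalitions. Hence the function $\pi$ given by $\pi(x)=1-\mu_x/2$ for winning $x$ and $\pi(x)=\mu_x/2$ for losing $x$ is monotone.

We realize $\pi$ by a simple game, using the tribes construction of Ben-Or and Linial~\cite{BL90}. Add disjoint committees of $b$ new players each, who play no role in~$v$. In the game~$u$, a coalition with old part $x$ wins if $\pi(x)=1$, or if $\pi(x)<1$ and it contains one of the first $\lceil-2^b\ln(1-\pi(x))\rceil$ committees. This is a simple game.

Keep $m$ fixed and let $b\to\infty$. The probability of winning in~$u$, given~$x$, tends to $\pi(x)$. There are $O(b2^b)$ new players, each with Banzhaf value at most $2^{1-b}$, so the sum of the squares of these values tends to~$0$. Therefore
\[
d(u,v)\to2^{-m-1}=2\eps\qquad\text{and}\qquad\norm{\chi(u)-\chi(v)}\to2^{-m}/\norm{h}=4\eps/\norm{h}\,.
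\]
So (c) forces $K\ge\norm{h}/4$. \qed
\end{proof}

\section{Simple Games without Short Trades}\label{sec_trades}

We now show that if a game is far from being weighted, then this can be seen on a small cube of coalitions. We group the players at random, as in Peres's proof that weighted majority is noise stable~\cite{Pe04}.

For every player $i$, choose independently and uniformly a sign $s_i\in\{-1,1\}$ and a group $\beta(i)\in\{1,\dots,m\}$. Define $\iota\colon\{-1,1\}^m\to\{-1,1\}^N$ by $\iota(y)_i=s_iy_{\beta(i)}$. We call $f\circ\iota$ a \emph{random minor} of~$f$. In this section, $K_0$ is the bound of Theorem~\ref{thm_main} for shortfall $\eps/8$, and
\[
m=\lceil48K_0^2/\eps^2\rceil\,,\qquad\delta=\left(\frac{\eps}{8(1+K_0)}\right)^2.
\]
Call a minor \emph{far} if it differs from every threshold function on more than a $\delta$-fraction of $\{-1,1\}^m$.

\begin{lemma}\label{lem_minor}
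If $(N,v)$ is a simple game with $d(v)>\eps$, then a random minor of $f=2v-1$ is far with probability at least $\eps/2$.
\end{lemma}

\begin{proof}
By Remark~\ref{rem}, $\min_h\sigma(f,h)>\eps$. We have $(1-fh)_+=\max_{0\le a\le1}a(1-fh)$. So linear programming duality yields a function $a\colon\{-1,1\}^N\to[0,1]$ with $\E a>\eps$ and $\E[afh]=0$ for all affine~$h$. Thus the Fourier expansion of $\phi=af$ has the form
\[
\phi(x)=\sum_{|S|\ge2}\hat\phi(S)\prod_{i\in S}x_i\,,\qquad\text{with}\quad\sum_S\hat\phi(S)^2=\E\phi^2\le1\,.
\]
Let $\eta(\iota)=\norm{\E_y[\phi(\iota(y))(1,y)]}$, and let $\mathrm{odd}(S)$ be the set of groups that contain an odd number of members of~$S$. Under $\iota$, the monomial of $S$ becomes $\prod_{i\in S}s_i\prod_{j\in\mathrm{odd}(S)}y_j$. Averaging first over the signs and then over the groups gives
\[
\E_\iota\,\eta(\iota)^2=\sum_{|S|\ge2}\hat\phi(S)^2\,\Pr\big[|\mathrm{odd}(S)|\le1\big]\,.
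\]
Each of these probabilities is at most $3/m$. To see this, pick distinct $i,j\in S$ and condition on $O=\mathrm{odd}(S\setminus\{i,j\})$. If $|O|\le1$, then the event requires $\beta(i)=\beta(j)$, $\beta(i)\in O$ or $\beta(j)\in O$. If $|O|\in\{2,3\}$, it requires $\beta(i)\in O$. If $|O|\ge4$, it is impossible. Hence $\E_\iota\,\eta(\iota)\le\sqrt{3/m}\le\eps/(4K_0)$.

Suppose that $f\circ\iota$ is not far. Apply Theorem~\ref{thm_main} to a threshold function that differs from it on at most a $\delta$-fraction of the points. By the Cauchy--Schwarz inequality, the resulting $h$ satisfies
\[
\sigma(f\circ\iota,h)\le\eps/8+(1+K_0)\sqrt\delta=\eps/4\,.
\]
As $0\le a\le1$, we have $a\circ\iota\le(\phi\circ\iota)h+(1-(f\circ\iota)h)_+$. Therefore
\[
\E_y\,a(\iota(y))\le K_0\,\eta(\iota)+\eps/4\,.
\]
If $f\circ\iota$ is far, then the left-hand side is still at most~$1$. For each fixed~$y$, the point $\iota(y)$ is uniformly distributed. Averaging over $\iota$ thus gives $\eps<\E a\le\Pr[\text{far}]+\eps/2$. \qed
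\end{proof}

\begin{theorem}\label{thm_trade}
Every simple game $(N,v)$ with $d(v)>\eps$ has a trade that involves at most $K(\eps)$ distinct coalitions and has length at most $2^{K(\eps)}$.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem_minor}, some minor $f\circ\iota$ is not a threshold function. By Gordan's theorem, $0$ lies in the convex hull of the vectors $f(\iota(y))(1,y)\in\{-1,1\}^{m+1}$. Take a minimal set of these vectors with this property. It has at most $m+2$ members, and their linear dependence is unique up to scaling. By Cramer's rule and Hadamard's inequality, its coefficients $\lambda_y$ can be taken to be positive integers of size at most $(m+1)^{(m+1)/2}$. Since $\iota$ is the restriction of a linear map,
\[
\sum_y\lambda_y\,f(\iota(y))\,(1,\iota(y))=0\,.
\]
Take each coalition $\iota(y)$ with multiplicity $\lambda_y$. The first coordinate says that equally many of them win and lose. The other coordinates then say that they form a trade. Its length is at most $(m+2)(m+1)^{(m+1)/2}$, and $m\le(1/\eps)^{O(\log\log(1/\eps))}$. \qed
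\end{proof}

In particular, the largest value of $d(v)$ among simple games with no trade of length at most $k$ tends to $0$ as $k\to\infty$, uniformly in the number of players.

\section{Algorithmic Aspects}\label{sec_algo}

We first consider the design of a weighted game with prescribed Banzhaf values. Like the algorithm in~\cite{DDFS14}, ours corrects the weights step by step using random coalitions. The gain comes from Theorem~\ref{thm_main}.

\begin{proposition}\label{prop_inverse}
Let $(N,v)$ be an unknown weighted voting game. Given $\gamma\in\R^{n+1}$ with $\norm{\gamma-\chi(v)}\le1/K(\eps)$, a randomized algorithm computes a weighted voting game $u$ with $\E\,d(u,v)\le\eps$, using at most $n^2K(\eps)$ arithmetic operations.
\end{proposition}

\begin{proof}
Let $K_0$ be the bound of Theorem~\ref{thm_main} for shortfall $\eps/8$. For $C$ large enough we have $\norm{\gamma-\chi(v)}\le\eps/(8K_0)$. On the convex set $\mathcal H$ of affine functions with $w\ge0$ and $\norm{h}\le K_0$, consider the convex function
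\[
\Phi(h)=\E\max\{1,|h(x)|\}-\ip{\gamma}{(\theta,w)}\,.
\]
For every real $t$ we have $(1-t)_+\le\max\{1,|t|\}-t\le2(1-t)_+$. We apply this with $t=f(x)h(x)$ and use $\E[fh]=\ip{\chi(v)}{(\theta,w)}$. This gives
\[
\sigma(f,h)-\eps/8\le\Phi(h)\le2\sigma(f,h)+\eps/8\qquad\text{for all }h\in\mathcal H\,.
\]
In particular, $\min_{\mathcal H}\Phi\le3\eps/8$.

For a random $x$, take the vector $\operatorname{sign}(h(x))(1,x)-\gamma$ if $|h(x)|>1$, and $-\gamma$ otherwise. Its expectation is a subgradient of $\Phi$ at~$h$. As $\norm{\chi(v)}\le1$, its norm is at most $G=\sqrt{n+1}+2$. After $T$ steps from the origin, the projected stochastic subgradient method returns $h\in\mathcal H$ with $\E\,\Phi(h)\le\min_{\mathcal H}\Phi+K_0G/\sqrt T$~\cite{NJLS09}. For $T=\lceil4K_0^2G^2/\eps^2\rceil$ we get $\E\,\sigma(f,h)\le\eps$. By Remark~\ref{rem}, we can output~$u_h$.

To project onto $\mathcal H$, set negative weights to zero and rescale if the norm exceeds~$K_0$. So each step takes $O(n)$ operations. \qed
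\end{proof}

Our second algorithm only needs to be told whether a given coalition wins. It never rejects a weighted game, since such a game has no trade.

\begin{proposition}
A randomized algorithm that evaluates $v$ on at most $K(\eps)$ coalitions and takes time $nK(\eps)$ finds, with probability at least $\frac23$, a trade in every simple game $(N,v)$ with $d(v)>\eps$. The multiplicities are given in binary.
\end{proposition}

\begin{proof}
Let $m$ and $\delta$ be as in Section~\ref{sec_trades}. Choose a random minor and evaluate it at $t=\lceil((m+1)^2+1)/\delta\rceil$ independent random points. By Chow's theorem there are at most $(2^m+1)^{m+1}\le2^{(m+1)^2}$ threshold functions of $m$ variables. So if the minor is far, then the probability that one of them agrees with all $t$ values is at most $2^{(m+1)^2}\mathrm{e}^{-\delta t}\le\frac12$.

If none agrees, then the proof of Theorem~\ref{thm_trade} applies to the sampled points. Linear programming finds the coefficients $\lambda_y$ in time polynomial in $m$ and~$t$. By Lemma~\ref{lem_minor}, one attempt succeeds with probability at least $\eps/4$, so $O(1/\eps)$ attempts suffice. \qed
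\end{proof}

\section{Conclusions}

Once an $\eps$-fraction of the coalitions may be disregarded, the margin of a weighted voting game, the size of its integer weights and the precision with which its Banzhaf values must be known are all governed by $(1/\eps)^{\Theta(\log\log(1/\eps))}$. The worst case is essentially attained by a game with about $\log(1/\eps)$ relevant players.

Three questions remain. First, we have not determined the constant in the exponent, and it would be interesting to know whether it is $\frac12+o(1)$. Second, we do not know whether the length $2^{K(\eps)}$ in Theorem~\ref{thm_trade} can be lowered to $K(\eps)$. Third, one may ask for the optimal bounds when Banzhaf values are replaced by Shapley--Shubik values. The players of a random coalition are then no longer independent, and the proof of Theorem~\ref{thm_inv} does not apply as it stands.

\begin{thebibliography}{99}

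\bibitem{AV97}
N.~Alon and V.~H. Vu.
\newblock Anti-Hadamard matrices, coin weighing, threshold gates, and indecomposable hypergraphs.
\newblock {\em Journal of Combinatorial Theory, Series A}, 79:133--160, 1997.

\bibitem{Ar81}
T.~V. Arak.
\newblock On the convergence rate in Kolmogorov's uniform limit theorem. I.
\newblock {\em Theory of Probability and its Applications}, 26:219--239, 1981.

\bibitem{BL90}
M.~Ben-Or and N.~Linial.
\newblock Collective coin flipping.
\newblock In {\em Randomness and Computation}, pages 91--115, 1990.

\bibitem{Bl21}
H.~F. Blichfeldt.
\newblock Notes on geometry of numbers.
\newblock {\em Bulletin of the American Mathematical Society}, 27, 1921.

\bibitem{Ch61}
C.~K. Chow.
\newblock On the characterization of threshold functions.
\newblock In {\em Proc. Symposium on Switching Circuit Theory and Logical Design}, pages 34--38, 1961.

\bibitem{DDFS14}
A.~De, I.~Diakonikolas, V.~Feldman, and R.~A. Servedio.
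\newblock Nearly optimal solutions for the Chow parameters problem and low-weight approximation of halfspaces.
\newblock {\em Journal of the ACM}, 61(2), Article 11, 2014.

\bibitem{DK19}
I.~Diakonikolas and D.~M. Kane.
\newblock Degree-$d$ Chow parameters robustly determine degree-$d$ PTFs (and algorithmic applications).
\newblock In {\em Proc. STOC}, 2019.

\bibitem{DP19}
I.~Diakonikolas and C.~Pavlou.
\newblock On the complexity of the inverse semivalue problem for weighted voting games.
\newblock In {\em Proc. AAAI}, 2019.

\bibitem{DS13}
I.~Diakonikolas and R.~A. Servedio.
\newblock Improved approximation of linear threshold functions.
\newblock {\em Computational Complexity}, 22:623--677, 2013.

\bibitem{DS79}
P.~Dubey and L.~S. Shapley.
\newblock Mathematical properties of the Banzhaf power index.
\newblock {\em Mathematics of Operations Research}, 4:99--131, 1979.

\bibitem{EH26}
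E.~Einy and O.~Haimanko.
\newblock Large player classes and approximately weighted voting.
\newblock arXiv:2610.08968, 2026.

\bibitem{El61}
C.~C. Elgot.
\newblock Truth functions realizable by single threshold organs.
\newblock In {\em Proc. Symposium on Switching Circuit Theory and Logical Design}, pages 225--245, 1961.

\bibitem{FK14}
J.~Freixas and S.~Kurz.
\newblock On $\alpha$-roughly weighted games.
\newblock {\em International Journal of Game Theory}, 43:659--692, 2014.

\bibitem{Go06}
P.~W. Goldberg.
\newblock A bound on the precision required to estimate a Boolean perceptron from its average satisfying assignment.
\newblock {\em SIAM Journal on Discrete Mathematics}, 20:328--343, 2006.

\bibitem{GHS13}
T.~Gvozdeva, L.~A. Hemaspaandra, and A.~Slinko.
\newblock Three hierarchies of simple games parameterized by ``resource'' parameters.
\newblock {\em International Journal of Game Theory}, 42:1--17, 2013.

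\bibitem{GS11}
T.~Gvozdeva and A.~Slinko.
\newblock Weighted and roughly weighted simple games.
\newblock {\em Mathematical Social Sciences}, 61:20--30, 2011.

\bibitem{Hal77}
G.~Hal\'asz.
\newblock Estimates for the concentration function of combinatorial number theory and probability.
\newblock {\em Periodica Mathematica Hungarica}, 8:197--211, 1977.

\bibitem{Ha94}
J.~H{\aa}stad.
\newblock On the size of weights for threshold gates.
\newblock {\em SIAM Journal on Discrete Mathematics}, 7:484--492, 1994.

\bibitem{HKKPP18}
F.~Hof, W.~Kern, S.~Kurz, K.~Pashkovich, and D.~Paulusma.
\newblock Simple games versus weighted voting games: Bounding the critical threshold value.
\newblock arXiv preprint, October 2018.

\bibitem{KM21}
A.~Kawana and T.~Matsui.
\newblock Trading transforms of non-weighted simple games and integer weights of weighted simple games.
\newblock arXiv:2101.07621, 2021.

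\bibitem{MORS10}
K.~Matulef, R.~O'Donnell, R.~Rubinfeld, and R.~A. Servedio.
\newblock Testing halfspaces.
\newblock {\em SIAM Journal on Computing}, 39:2004--2047, 2010.

\bibitem{MTT61}
S.~Muroga, I.~Toda, and S.~Takasu.
\newblock Theory of majority decision elements.
\newblock {\em Journal of the Franklin Institute}, 271:376--418, 1961.

\bibitem{NJLS09}
A.~Nemirovski, A.~Juditsky, G.~Lan, and A.~Shapiro.
\newblock Robust stochastic approximation approach to stochastic programming.
\newblock {\em SIAM Journal on Optimization}, 19:1574--1609, 2009.

\bibitem{NV11}
H.~Nguyen and V.~Vu.
\newblock Optimal inverse Littlewood--Offord theorems.
\newblock {\em Advances in Mathematics}, 226:5298--5319, 2011.

\bibitem{OS11}
R.~O'Donnell and R.~A. Servedio.
\newblock The Chow parameters problem.
\newblock {\em SIAM Journal on Computing}, 40:165--199, 2011.

\bibitem{Pe04}
Y.~Peres.
\newblock Noise stability of weighted majority.
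\newblock arXiv:math/0412377, 2004.

\bibitem{RV08}
M.~Rudelson and R.~Vershynin.
\newblock The Littlewood--Offord problem and invertibility of random matrices.
\newblock {\em Advances in Mathematics}, 218:600--633, 2008.

\bibitem{Se07}
R.~A. Servedio.
\newblock Every linear threshold function has a low-weight approximator.
\newblock {\em Computational Complexity}, 16:180--209, 2007.

\bibitem{TV09}
T.~Tao and V.~Vu.
\newblock Inverse Littlewood--Offord theorems and the condition number of random discrete matrices.
\newblock {\em Annals of Mathematics}, 169:595--632, 2009.

\bibitem{TZ92}
A.~D. Taylor and W.~S. Zwicker.
\newblock A characterization of weighted voting.
\newblock {\em Proceedings of the American Mathematical Society}, 115:1089--1094, 1992.

\bibitem{TZ99}
A.~D. Taylor and W.~S. Zwicker.
\newblock {\em Simple Games: Desirability Relations, Trading, Pseudoweightings}.
\newblock Princeton University Press, 1999.

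\end{thebibliography}

\end{document}
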